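\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\zb}{\overline{\mathbb{Z}}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Sparsity of cusps and the Green--Griffiths--Lang conjecture]{Sparsity of cusps and the Green--Griffiths--Lang conjecture for complex hyperbolic manifolds}
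\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Green--Griffiths--Lang conjecture for the toroidal
compactification of every complex hyperbolic manifold with unipotent
cusps and of large dimension $n$. Apart from the boundary, the
exceptional locus has dimension $O(\log n\log\log n)$. We show that
the largest possible ratio between the number of cusps and the volume
of such a manifold is $n^{-n+o(n)}$. We also prove that the Euler
characteristic of a non-uniform lattice in $\PU(1,n)$ grows
superexponentially with $n$ in absolute value. The lattices need not
be arithmetic, and the results hold without passing to finite covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Denote by $\hh^{n}$, $n\geq 2$, the complex ball with its metric of
holomorphic sectional curvature $-1$. Let $\Gamma\leq\PU(1,n)$ be a
torsion-free non-uniform lattice whose parabolic elements are
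unipotent. By \cite{Ash} and \cite{Mok}, the manifold
$X^{o}=\hh^{n}/\Gamma$ is the complement, in a smooth projective
variety $X$, of a disjoint union $D=\coprod_{i=1}^{q}D_{i}$ of abelian
varieties with anti-ample normal bundles. There is one $D_{i}$ for each
cusp. In this paper a \emph{toroidal compactification} is a pair
$(X,D)$ of this kind. We put
\[
L:=\frac{1}{n+1}(K_{X}+D).
\]

Much of the geometry of $X$ depends on how large a multiple of $D$ can
be subtracted from $L$ before positivity is lost. G.~Di Cerbo and
L.~F.~Di Cerbo \cite{DD} gave an answer independent of $\Gamma$, namely
that $L-tD$ is ample for $0<t<\frac{2}{3(n+1)}$, and deduced from it a
series of effective results. Bakker and Tsimerman \cite{BT} extended
the range to $0<t<\frac{1}{2\pi}$. For ampleness this is the right
order of magnitude. Indeed, Memariansorkhabi and Yeung \cite{MY} have
found in every dimension toroidal compactifications containing a
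rational curve $C$ with $L\cdot C=1$ and $D\cdot C=4$.

Our main technical result says that bigness behaves differently. It
persists until $t$ is almost as large as the dimension, on $X$ and on
each of its subvarieties.

\begin{theorem}\label{main}
Let $(X,D)$ be a toroidal compactification of dimension $n$, and let
$Y\not\subset D$ be an irreducible subvariety of dimension $m\geq1$.
Then
\[
(-1)^{m-1}D^{m}\cdot Y\leq\left(\frac{1500\log^{2}n}{m}\right)^{m}L^{m}\cdot Y,
\]
and $(L-tD)|_{Y}$ is big for $0\leq t\leq m/(1500\log^{2}n)$. In
particular, $K_{X}+\alpha D$ is big for all
$\alpha\geq 1-n(n+1)/(1500\log^{2}n)$.
\end{theorem}

For $Y=X$ the inequality is sharp up to the factor $1500\log^{2}n$, see
Proposition \ref{sharp}. We now describe three applications, which are
proved in Section \ref{applications}.

The variety $X$ is of general type when $n\geq4$ by \cite{BT}. The
conjectures of Green--Griffiths \cite{GG} and Lang \cite{Lang} then
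predict that a single proper subvariety of $X$ contains all entire
curves and all subvarieties which are not of general type. We prove
this in large dimension, with a strong bound on the exceptional locus.

\begin{theorem}\label{GGL}
Let $(X,D)$ be a toroidal compactification of dimension $n\geq10^{5}$.
There is a Zariski closed subset $Z\subsetneq X$ with
\[
\dim Z<2500\,\log n\,\log\log n
\]
such that:
\begin{enumerate}
\item every non-constant holomorphic map $\cc\to X$ has image in
$Z\cup D$;
\item every irreducible subvariety of positive dimension not contained
in $Z\cup D$ is of general type;
\item every irreducible curve $C\not\subset Z\cup D$ of geometric genus
$g$ satisfies $2g-2\geq\frac{1}{10}L\cdot C$.
\end{enumerate}
\end{theorem}

Nadel \cite{Nadel} and Brunebarbe \cite{Bru} obtained statements of
this kind, with $Z$ empty, on sufficiently deep finite covers.
Effective versions require a lower bound on the ramification along $D$
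or on the depth of the cusps, see \cite{BT} and the account in
\cite{MY}. Without such hypotheses, Cadorel \cite{Cad} proved that the
subvarieties of dimension at least six which meet $X^{o}$ are of
general type. The examples of \cite{MY} show that in no dimension can
$Z$ always be taken empty. As far as we know, Theorem \ref{GGL} is new
even for arithmetic lattices.

The second application concerns the number of cusps. Bounds in terms of
the volume were given by Parker \cite{Parker}, by Hwang \cite{Hwang},
and in \cite{DD} and \cite{BT}. For unipotent cusps, \cite{Parker} and
\cite{BT} give $q\leq n2^{-n}\Vol(X^{o})$. The true decay turns out to
be factorial.

\begin{theorem}\label{cusps}
Let $(X,D)$ be a toroidal compactification of dimension $n$ with $q$
cusps. Then
\[
q\leq n\left(\frac{117\log^{2}n}{n}\right)^{n}\Vol(X^{o}).
\]
For every large $n$ there is an example with
$q\geq\Vol(X^{o})/((16\pi)^{n}n!)$. Hence the supremum of
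$q/\Vol(X^{o})$ in dimension $n$ is $n^{-n+o(n)}$.
\end{theorem}

The estimate behind Theorem \ref{main} also holds in the presence of
torsion. This gives the third application, in which $\chi(\Gamma)$ is
the orbifold Euler characteristic of $\hh^{n}/\Gamma$.

\begin{theorem}\label{euler}
Let $\Gamma$ be any non-uniform lattice in $\PU(1,n)$, $n\geq72$, and
let $q$ be the number of its cusps. Then
\[
|\chi(\Gamma)|\geq q\left(\frac{n}{9000\log^{2}n}\right)^{n}.
\]
\end{theorem}

Superexponential growth was known for arithmetic lattices, whose
minimal covolume was computed by Emery and Stover \cite{ES}. For
arbitrary lattices, the lower bounds on $|\chi(\Gamma)|$ coming from
\cite{Parker} and \cite{AW} tend to zero with $n$. Theorem \ref{euler}
makes Wang's finiteness theorem for non-uniform lattices valid in all
dimensions at once, see Corollary \ref{wang}.

Let us explain the method. The arguments of \cite{Parker} and \cite{BT}
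use horoballs which are small enough to be disjoint. We use much larger
horoballs, and bound the number of those which contain a given point.
Each horoball determines a nilpotent matrix of rank one. By rigidity its
entries are algebraic integers, and by Hodge theory all its Galois
conjugates are no larger than the matrix itself. The essential step is
then a Diophantine statement, Proposition \ref{powers}, which limits the
number of such matrices \emph{independently of the number field}
containing their entries.

The constants are explicit but large. For $Y=X$, Theorem \ref{main}
improves on \cite{BT} only from about $n=25000$ on, and we obtain
nothing new in low dimension.

\subsection{Preliminaries}\label{preliminaries}

Here $\Gamma$ is an arbitrary non-uniform lattice in $\PU(1,n)$. The
standard facts below can be found in \cite{GR}, \cite{Mok} and
\cite{BT}.

Let $V=\cc^{n+1}$ carry a Hermitian form $\la\cdot,\cdot\ra$, linear in
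the first variable, with $n$ positive eigenvalues and one negative
eigenvalue. The points of $\hh^{n}$ are the negative lines. Each point
$x$ defines a positive definite Hermitian norm
\[
\|v\|_{x}^{2}=\la v,v\ra+2\frac{|\la v,x\ra|^{2}}{|\la x,x\ra|},
\]
and we use the same symbol for the operator norm.

Let $\xi$ be a parabolic fixed point of $\Gamma$, represented by a null
vector $v$. The Heisenberg group at $\xi$ is generated by the unipotent
maps
\begin{equation}\label{eichler}
E_{w}(u)=u+\la u,v\ra w-\la u,w\ra v-\tfrac12\la w,w\ra\la u,v\ra v,
\qquad w\in v^{\perp}.
\end{equation}
Its center consists of the maps $1+ci\la\cdot,v\ra v$ with $c\in\rr$,
and the commutator of $E_{w}$ and $E_{w'}$ is the one with
$c=2\im\la w,w'\ra$. The stabilizer $\Gamma_{\xi}$ meets the Heisenberg
group in a cocompact lattice $\Lambda_{\xi}$, and
$\Gamma_{\xi}/\Lambda_{\xi}$ is a finite subgroup of $\mathrm{U}(n-1)$.
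We scale $v=v_{\xi}$ so that the center of $\Lambda_{\xi}$ is generated
by
\[
T_{\xi}=1+N_{\xi},\qquad N_{\xi}=i\la\cdot,v_{\xi}\ra v_{\xi}.
\]
If $\eta\neq\xi$ is another parabolic fixed point, then $T_{\xi}$ and
$T_{\eta}$ act trivially on the orthogonal complement of the plane
spanned by $v_{\xi}$ and $v_{\eta}$. They therefore act on this plane as
a discrete subgroup of $\mathrm{SL}_{2}(\cc)$, and Shimizu's lemma gives
\begin{equation}\label{shimizu}
|\la v_{\xi},v_{\eta}\ra|\geq1.
\end{equation}

There are Siegel coordinates $(z,\tau)\in\cc^{n-1}\times\cc$ in which
$\hh^{n}$ is the domain $y:=\im\tau-|z|^{2}>0$ and $T_{\xi}$ is
$\tau\mapsto\tau+1$. In these coordinates
\[
\|N_{\xi}\|_{x}=\|v_{\xi}\|_{x}^{2}=1/y(x).
\]
Thus $\{x:\|N_{\xi}\|_{x}\leq s\}$ is a horoball at $\xi$ which grows
with $s$. The overlap of these horoballs is measured by the
$\Gamma$-invariant function
\[
\nu(x,s):=\#\{\xi:\|N_{\xi}\|_{x}\leq s\},
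\]
where $\xi$ runs over all parabolic fixed points of $\Gamma$.

Write $dd^{c}=\frac{i}{2\pi}\partial\bar\partial$. The form
$\omega=-dd^{c}\log y$ is invariant under $\PU(1,n)$, and $4\pi\omega$ is
the K\"ahler form of $\hh^{n}$. With the Gauss--Bonnet formula this gives
\begin{equation}\label{gaussbonnet}
\Vol(\hh^{n}/\Gamma)=\frac{(4\pi)^{n}}{n!}\int_{\hh^{n}/\Gamma}\omega^{n},
\qquad
|\chi(\Gamma)|=(n+1)\int_{\hh^{n}/\Gamma}\omega^{n}.
\end{equation}
The quotient $\hh^{n}/\Lambda_{\xi}$ is the punctured unit disc bundle in
a negative line bundle over an abelian variety $A_{\xi}$. The fiber
coordinate is $e^{2\pi i\tau}$ and the squared norm is $e^{-4\pi y}$. The
form $\beta=dd^{c}(-4\pi y)$ comes from $A_{\xi}$, where it represents
the first Chern class of the dual bundle. This class is the commutator
pairing of $\Lambda_{\xi}$. If $\mathrm{Pf}_{\xi}\geq 1$ is the absolute
value of its Pfaffian, then
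\begin{equation}\label{pfaffian}
\delta_{\xi}:=\int_{A_{\xi}}\beta^{n-1}=(n-1)!\,\mathrm{Pf}_{\xi}\geq(n-1)!.
\end{equation}

Suppose finally that $\Gamma$ defines a toroidal compactification
$(X,D)$. A neighborhood of the zero section $A_{\xi}$ is then identified
with a neighborhood of a component of $D$. The divisor $K_{X}+D$ is nef
and restricts trivially to $D$. In the invariant metric, whose curvature
is $(n+1)\omega$, its local generator
$dz_{1}\wedge\dots\wedge dz_{n-1}\wedge d\tau$ has squared norm a constant
multiple of $y^{n+1}$. This metric is good in the sense of Mumford
\cite{Mumford}, so that
\[
L^{m}\cdot Y=\int_{Y\setminus D}\omega^{m}>0
\]
for every irreducible $Y\not\subset D$ of dimension $m$. For such $Y$ we
abbreviate $\delta(Y):=(-1)^{m-1}D^{m}\cdot Y\geq0$. Note that $\delta(X)$
is the sum of the numbers $\delta_{\xi}$ over the cusps.

\section{A sparsity theorem}

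In this section we prove Theorem \ref{main}. It is a consequence of the
following pointwise bound.

\begin{theorem}\label{sparse}
Let $\Gamma$ be any non-uniform lattice in $\PU(1,n)$ and let
$x\in\hh^{n}$. If $s<1$, then $\nu(x,s)\leq1$. If $n\geq15$,
$1\leq s\leq n$, and $\lambda\geq4$ satisfies
\begin{equation}\label{condition}
\lambda\geq21\,s\log(n+1)\log(s\lambda),
\end{equation}
then $\nu(x,s)\leq e^{\lambda}$.
\end{theorem}

A packing argument based on \eqref{shimizu} gives only a bound
exponential in $n$. To do better we use the arithmetic properties shared
by all complex hyperbolic lattices. We write $\zb$ for the ring of all
algebraic integers.

\begin{theorem}[Baldi--Ullmo, Bader--Fisher--Miller--Stover]\label{rigid}
Let $\Gamma'\leq\SU(1,n)$, $n\geq2$, be a torsion-free lattice.
\begin{enumerate}
\item For all $\gamma\in\Gamma'$ we have $\tr\Ad\gamma\in\zb$.
\item Suppose that the parabolic elements of $\Gamma'$ are unipotent.
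Then for every $\sigma\in\Aut(\cc)$ the representation
$\gamma\mapsto\sigma(\gamma)\in\mathrm{SL}_{n+1}(\cc)$ is the monodromy of
a polarized complex variation of Hodge structure on $\hh^{n}/\Gamma'$.
\end{enumerate}
\end{theorem}

See Theorem 1.3.1 and Section 4.2 in \cite{BU}, and also \cite{BFMS} and
Section 2.2 in \cite{HZ}. Both parts start from the cohomological
rigidity proved by Garland and Raghunathan \cite{GR}. The first then
follows from the integrality theorem of Esnault and Groechenig \cite{EG}.
The second follows from the work of Simpson \cite{Simpson} and Mochizuki
\cite{Mochizuki}, since rigidity is preserved by $\sigma$.

Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\SU(1,n)$. It
contains all the $T_{\xi}$.

\begin{lemma}\label{integral}
There are a number field $F$ and a basis of $V$ in which
$\widetilde\Gamma\leq\mathrm{SL}_{n+1}(\oo_{F})$. The subgroup
$\Gamma'=\{\gamma\in\widetilde\Gamma:\gamma\equiv1\bmod3\}$ is a
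torsion-free lattice whose parabolic elements are unipotent.
\end{lemma}

\begin{proof}
Let $\gamma\in\widetilde\Gamma$ have eigenvalues
$\lambda_{0},\dots,\lambda_{n}$. Some power of $\gamma$ lies in a
torsion-free sublattice. Applying Theorem \ref{rigid} to the powers of
that element, we see that the eigenvalues $\lambda_{i}/\lambda_{j}$ of
$\Ad\gamma$ are algebraic integers. So is
$\lambda_{i}^{n+1}=\prod_{j}\lambda_{i}/\lambda_{j}$, and hence
$\tr\gamma\in\zb$. A finitely generated irreducible subgroup of
$\mathrm{SL}_{n+1}(\cc)$ with traces in $\zb$ is conjugate into some
$\mathrm{SL}_{n+1}(\oo_{F})$, see Section 2 in \cite{Bass}.

The eigenvalues of a torsion element or of a parabolic element of
$\widetilde\Gamma$ are roots of unity. A root of unity congruent to $1$
modulo $3$ equals $1$, which proves the second assertion.
\end{proof}

We fix this basis and let $\Aut(\cc)$ act on vectors and matrices through
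their entries. The next step is to control the Hodge types of the
conjugate variations. The presence of a cusp makes this possible.

\begin{lemma}\label{types}
For every $\sigma\in\Aut(\cc)$, the variation of Hodge structure on
$\hh^{n}/\Gamma'$ given by Theorem \ref{rigid} satisfies $F^{p-1}=V$ and
$F^{p+1}=0$ for some integer $p$.
\end{lemma}

\begin{proof}
Fix a parabolic fixed point $\xi$, and set
\[
N=\sigma(N_{\xi}),\quad W_{-1}=N(V),\quad W_{0}=\ker N,\quad
U=W_{0}/W_{-1}.
\]
The spaces $W_{-1}$ and $V/W_{0}$ are lines. We claim that
\begin{equation}\label{invariant}
\text{every $\sigma(\Gamma'_{\xi})$-invariant subspace $0\neq H\subsetneq V$
satisfies }W_{-1}\subset H\subset W_{0}.
\end{equation}
It suffices to check this for $\sigma=\mathrm{id}$. In that case $H$ is
invariant under the whole Heisenberg group, in which $\Gamma'_{\xi}$ is
Zariski dense, and \eqref{invariant} follows from \eqref{eichler}.

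We use the nilpotent orbit theorem and the limit mixed Hodge structure,
Theorems 4.12 and 6.16 in \cite{Schmid}; for complex coefficients see
\cite{SS} and \cite{Deng}. They give the following. The limit filtration
\[
F_{z}=\lim_{\im\tau\to\infty}e^{-\tau N}F(z,\tau)
\]
is holomorphic in $z\in\cc^{n-1}$, satisfies Griffiths transversality in
$z$, and has $NF_{z}^{a}\subset F_{z}^{a-1}$. It induces on $U$ a Hodge
structure polarized by a form independent of $z$. Moreover $N$ is an
isomorphism of type $(-1,-1)$ from $V/W_{0}$ to $W_{-1}$. The last
property means that there is an integer $p$ with
\begin{equation}\label{levels}
F_{z}^{p}\not\subset W_{0},\quad F_{z}^{p+1}\subset W_{0},\quad
W_{-1}\subset F_{z}^{p-1},\quad W_{-1}\not\subset F_{z}^{p}.
\end{equation}
The first and last conditions are open in $z$ and determine $p$, so $p$
is constant. The filtrations induced on $U$ then define a horizontal
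holomorphic map from $\cc^{n-1}$ to a period domain. Such a map is
constant, because period domains are negatively curved in the horizontal
directions \cite{GS}.

We deduce that $F_{z}^{p-1}$ and $F_{z}^{p+1}$ do not depend on $z$. The
space $F_{z}^{p-1}\cap W_{0}$ is the preimage of $F^{p-1}U$, so it is
constant. Together with a local section of $F_{z}^{p}$ lying outside
$W_{0}$, it spans $F_{z}^{p-1}$. By transversality $F_{z}^{p-1}$ is
stable under differentiation, hence constant. Next, $F_{z}^{p+1}$ projects
isomorphically onto $F^{p+1}U$. The derivatives of the section lifting a
fixed vector lie in $W_{-1}\cap F_{z}^{p}=0$. Thus $F_{z}^{p+1}$ is
constant as well.

If $\gamma\in\Gamma'_{\xi}$ translates $z$ by $z_{\gamma}$, equivariance
of the period map gives $F_{z+z_{\gamma}}=e^{cN}\sigma(\gamma)F_{z}$ for
some $c=c(z,\gamma)\in\cc$. The constant spaces $F_{z}^{p-1}$ and
$F_{z}^{p+1}$ are stable under $N$ by \eqref{levels}, so they are
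invariant under $\sigma(\Gamma'_{\xi})$. Now \eqref{invariant} and
\eqref{levels} force $F_{z}^{p-1}=V$ and $F_{z}^{p+1}=0$. The filtration
$F(z,\tau)$ has the same ranks as $F_{z}$.
\end{proof}

We can now apply the Schwarz lemma. The analogous bound on the conjugates
of traces is familiar for Fuchsian groups with a modular embedding, see
\cite{SW}.

\begin{corollary}\label{conjugates}
For every $x\in\hh^{n}$ and $\sigma\in\Aut(\cc)$ there is a positive
definite Hermitian norm $\|\cdot\|_{x,\sigma}$ on $V$ such that
\[
\|\sigma(N_{\xi})\|_{x,\sigma}\leq\|N_{\xi}\|_{x}
\]
for all parabolic fixed points $\xi$ of $\Gamma$.
\end{corollary}

\begin{proof}
Take the Hodge norm at $x$ of the variation in Lemma \ref{types}. The
polarization is definite on $F^{p}(x)$, and definite of the opposite sign
on $F^{p}(x)^{\perp}$. Given another point $x'$, parametrize the complex
geodesic through $x$ and $x'$ by the unit disc, with $x=0$ and
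$x'=r\in(0,1)$. Along the disc, $F^{p}$ is the graph of a holomorphic
family of strict contractions $B(\zeta):F^{p}(x)\to F^{p}(x)^{\perp}$ with
$B(0)=0$. The Schwarz lemma gives $\|B(r)\|\leq r$. The singular value
decomposition of $B(r)$ reduces the comparison of the two Hodge norms to
the case of signature $(1,1)$, and yields
\[
\|u\|_{x',\sigma}^{2}\leq\frac{1+r}{1-r}\,\|u\|_{x,\sigma}^{2}
\qquad(u\in V).
\]
The same inequality holds for $\|\cdot\|_{x'}$ and $\|\cdot\|_{x}$, where
the constant is attained. Taking $x'=\gamma^{-1}x$, we get
$\|\sigma(\gamma)\|_{x,\sigma}\leq\|\gamma\|_{x}$ for all
$\gamma\in\Gamma'$. Apply this to the powers $T_{\xi}^{k}=1+kN_{\xi}$ which
lie in $\Gamma'$, divide by $k$, and let $k\to\infty$.
\end{proof}

We come to the Diophantine step. Denote by $A\circ B$ the entrywise
product of two matrices, and by $A^{\circ k}$ the entrywise power, with
$A^{\circ0}$ the matrix of ones. Recall that
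$\rk(A\circ B)\leq\rk A\cdot\rk B$.

\begin{proposition}\label{powers}
Let $d\geq16$ and $1\leq s\leq d$. Let $a_{1},\dots,a_{\mu}$ be column
vectors and $b_{1},\dots,b_{\mu}$ row vectors in $\zb^{d}$, and put
$M=(b_{i}a_{j})_{i,j}$. Assume that:
\begin{enumerate}
\item for each $\sigma\in\Aut(\cc)$ there is a positive definite Hermitian
norm on $\cc^{d}$ with $\|\sigma a_{i}\|\,\|\sigma b_{i}\|\leq s$ for all
$i$, rows being measured in the dual norm;
\item $M$ becomes Hermitian after multiplying its rows and columns by
non-zero complex numbers.
\end{enumerate}
Then for all $k\geq0$
\[
\rk M^{\circ k}\leq\left(1+\frac{k}{10s}\right)^{20s\log d}.
\]
\end{proposition}

\begin{proof}
Write $\kappa=10s$, $r(k)=\rk M^{\circ k}$ and
$w(k)=(1+k/\kappa)^{2\kappa\log d}$. Since $r(k)\leq\mu$, the ratio
$r(k)/w(k)$ attains its maximum. Fix a $k$ where it does, and suppose
that the maximum is larger than one. From $d^{k}\geq r(k)>w(k)$ we get
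$k/\kappa>2\log(1+k/\kappa)$, which implies $k/\kappa>5/2$. Setting
$P=1+k/\kappa$, we have
\begin{equation}\label{kP}
k/P>\tfrac57\kappa=\tfrac{50}{7}s.
\end{equation}
By maximality, for $0\leq j\leq k$,
\begin{equation}\label{decay}
r(k-j)\leq r(k)\left(1-\frac{j}{k+\kappa}\right)^{2\kappa\log d}
\leq r(k)\,d^{-2j/P}.
\end{equation}

Put $u=r(k)$. By assumption (2), $M^{\circ k}$ has a non-zero principal
minor $\Delta$ of size $u$, say on the index set $I$. The entries of
$M^{\circ k}$ are the pairings of $b_{i}^{\otimes k}$ with
$a_{j}^{\otimes k}$. Hence $\Delta$ is the pairing of
$\bigwedge_{i\in I}b_{i}^{\otimes k}$ with
$\bigwedge_{i\in I}a_{i}^{\otimes k}$, and Hadamard's inequality gives
\begin{equation}\label{upper}
|\sigma\Delta|\leq\prod_{i\in I}\|\sigma a_{i}\|^{k}\|\sigma b_{i}\|^{k}\leq s^{ku}
\qquad\text{for all }\sigma\in\Aut(\cc).
\end{equation}

We now show that $\Delta$ is highly divisible. Let $p$ be a prime with
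$P\leq p\leq k$, and let $h=\lfloor k/p\rfloor$. Let $\Phi$ be the matrix
formed like $M$ after raising every coordinate of every $a_{j}$ and
$b_{i}$ to the $p$-th power. Then $\rk\Phi\leq d$ and
$M^{\circ p}\equiv\Phi\bmod p$. Therefore
\[
M^{\circ(k-ph)}\circ(M^{\circ p}-\Phi)^{\circ h}=p^{h}A
\]
for some matrix $A$ over $\zb$. Expanding the left side, we obtain
\[
M^{\circ k}=p^{h}A+B,\qquad
B=\sum_{l=1}^{h}(-1)^{l-1}\binom{h}{l}\Phi^{\circ l}\circ M^{\circ(k-pl)}.
\]
Since $p\geq P$, inequality \eqref{decay} gives
\[
\rk B\leq\sum_{l=1}^{h}d^{l}\,r(k-pl)\leq u\sum_{l\geq1}d^{-l}=\frac{u}{d-1}.
\]
Expand $\Delta$ by multilinearity in the columns. A term with more than
$\rk B$ columns taken from $B$ vanishes. Hence $p^{h(u-\rk B)}$ divides
$\Delta$ in $\zb$. Doing this for all such primes, we find a positive
integer $Q$ dividing $\Delta$ with
\[
\log Q\geq u\,\frac{d-2}{d-1}\sum_{p\geq P}\left\lfloor\frac kp\right\rfloor\log p.
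\]

Recall that $\sum_{p}\frac{\log p}{p(p-1)}<0.76$, and that
$\sum_{p\leq P}\frac{\log p}{p}<\log P$ for $P>1$, see \cite{RS}. By
Legendre's formula and \eqref{kP},
\[
\sum_{p\geq P}\left\lfloor\frac kp\right\rfloor\log p
\geq\log k!-0.76k-k\log P
\geq k\left(\log\frac kP-1.76\right)\geq k(\log s+0.2).
\]
The non-zero algebraic integer $\Delta/Q$ has a conjugate of absolute
value at least one. So $Q\leq s^{ku}$ by \eqref{upper}, and
\[
\frac{d-2}{d-1}(\log s+0.2)\leq\log s.
\]
This says that $0.2(d-2)\leq\log s\leq\log d$, which is false for
$d\geq16$.
\end{proof}

\begin{remark}
Bounding a set of vectors through the ranks of the entrywise powers of
its Gram matrix goes back to Delsarte, Goethals and Seidel \cite{DGS}.
It has been used to count short vectors in integral lattices over $\zz$
\cite{RSD}. There the inner products take few values, which fails over
number fields of unbounded degree. Our substitute combines the Frobenius
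congruence, as in Dobrowolski's theorem \cite{Dob}, with the comparison
of the size and the divisibility of a determinant, as in \cite{HBdet}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $S$ be a finite set of parabolic fixed points with
$\|N_{\xi}\|_{x}\leq s$. Choose orthonormal coordinates in which $x$ is
the center of the ball. Then $v_{\xi}=c_{\xi}(\zeta_{\xi},1)$, where
$\zeta_{\xi}\in\cc^{n}$ is a unit vector and $2|c_{\xi}|^{2}\leq s$.
Consider the Hermitian matrix
\[
G_{\xi\eta}=1-(\zeta_{\eta},\zeta_{\xi})
=-\frac{\la v_{\eta},v_{\xi}\ra}{c_{\eta}\overline{c_{\xi}}}.
\]
Its diagonal is zero. By \eqref{shimizu}, its other entries satisfy
$2/s\leq|G_{\xi\eta}|\leq2$. This settles the case $s<1$.

For the second assertion, suppose that $\nu(x,s)>e^{\lambda}$ and take $S$
with $\lfloor e^{\lambda}\rfloor+1$ elements. By Lemma \ref{integral},
each $N_{\xi}$ is a matrix of rank one over $\zb$. Finitely generated
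ideals of $\zb$ are principal, so $N_{\xi}=a_{\xi}b_{\xi}$ for a column
$a_{\xi}$ and a row $b_{\xi}$ over $\zb$. The operator norm of
$\sigma(N_{\xi})$ is $\|\sigma a_{\xi}\|\,\|\sigma b_{\xi}\|$. Thus
Corollary \ref{conjugates} gives assumption (1) of Proposition
\ref{powers}, with $d=n+1$. Moreover $a_{\xi}$ is proportional to
$v_{\xi}$ and $b_{\xi}$ to $\la\cdot,v_{\xi}\ra$. Hence
$M=(b_{\xi}a_{\eta})$ is obtained from $G$ by scaling rows and columns.
This gives assumption (2), and shows that
$\rk G^{\circ j}=\rk M^{\circ j}$ for all $j$.

By the parallelogram law, for $\xi\neq\eta$,
\[
|1-G_{\xi\eta}/2|^{2}\leq1-|G_{\xi\eta}|^{2}/4\leq e^{-1/s^{2}}.
\]
Let $k=\lfloor2s^{2}\lambda\rfloor+1$. The matrix with entries
$(1-G_{\xi\eta}/2)^{k}$ has ones on the diagonal, and its other entries
have absolute value less than $e^{-\lambda}$. It is strictly diagonally
dominant, hence invertible. It is also a linear combination of
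$G^{\circ0},\dots,G^{\circ k}$. By Proposition \ref{powers},
\[
\#S\leq(k+1)\left(1+\frac{k}{10s}\right)^{20s\log(n+1)}.
\]
Since $s\geq1$ and $\lambda\geq4$, we have $k+1\leq(s\lambda)^{2}$ and
$1+k/(10s)\leq s\lambda$. It follows that
\[
\log\#S\leq\bigl(2+20s\log(n+1)\bigr)\log(s\lambda)
\leq21s\log(n+1)\log(s\lambda)\leq\lambda,
\]
a contradiction.
\end{proof}

Two choices of the parameters will be needed.

\begin{corollary}\label{choices}
Let $\Gamma$ be any non-uniform lattice in $\PU(1,n)$ and let
$1\leq m\leq n$. Then $\nu(x,s)\leq e^{m}$ for all $x$ in each of the
following cases:
\begin{enumerate}
\item $s=m/(43\log^{2}n)$;
\item $s=18$, $n\geq10^{5}$ and $m\geq2500\log n\log\log n$.
\end{enumerate}
\end{corollary}

\begin{proof}
We check \eqref{condition} with $\lambda=m$. In the first case we may
assume $s\geq1$, which forces $n\geq m\geq21$. Then
$\log(sm)\leq2\log n$ and $42\log(n+1)\leq43\log n$, as required.

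In the second case we need $m/\log(18m)\geq378\log(n+1)$. The left side
increases with $m$, so it is enough to consider the real number
$m=2500\log n\log\log n$. As $\log\log n>2.44$, we then have
$\log(18m)\leq6\log\log n$. Finally $6\cdot378\log(n+1)\leq2500\log n$.
\end{proof}

We next integrate $\nu$ over a subvariety. The computation is the
Lelong-type monotonicity used in \cite{BT}. We carry it out on the cover
belonging to a cusp, so that the horoballs need not be embedded in
$X^{o}$.

\begin{lemma}\label{volume}
For any non-uniform lattice, any parabolic fixed point $\xi$ and any
$s>0$,
\begin{equation}\label{horoball}
\int_{\{y\geq1/s\}/\Lambda_{\xi}}\omega^{n}=\left(\frac{s}{4\pi}\right)^{n}\delta_{\xi}.
\end{equation}
If $(X,D)$ is a toroidal compactification and $Y\not\subset D$ is an
irreducible subvariety of dimension $m\geq1$, then
\[
\int_{Y\setminus D}\nu(x,s)\,\omega^{m}\geq\left(\frac{s}{4\pi}\right)^{m}\delta(Y),
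\]
with equality for $Y=X$.
\end{lemma}

\begin{proof}
Put $\varphi=-4\pi y$, so that $dd^{c}\varphi=\beta$ on
$\hh^{n}/\Lambda_{\xi}$. Then
\begin{equation}\label{omega}
\omega=\frac{\beta}{-\varphi}+\frac{d\varphi\wedge d^{c}\varphi}{\varphi^{2}},
\qquad
\omega^{m}=d\left((-\varphi)^{-m}d^{c}\varphi\wedge\beta^{m-1}\right).
\end{equation}
Let $Y'$ be a closed analytic subset of pure dimension $m$ of the disc
bundle $(\hh^{n}/\Lambda_{\xi})\cup A_{\xi}$, with no component inside
$A_{\xi}$. The set $\{y\geq a\}\cup A_{\xi}$ is compact for $a>0$. Apply
the Stokes and Poincar\'e--Lelong formulas on a resolution of $Y'$. For
almost all $a$ they give
\[
I(a):=\int_{Y'\cap\{y=a\}}d^{c}\varphi\wedge\beta^{m-1}
=\int_{Y'\cap\{y>a\}}\beta^{m}+\int_{Y'\cdot A_{\xi}}\beta^{m-1}.
\]
In particular $I(a)$ stays bounded as $a\to\infty$. By \eqref{omega},
\[
\int_{Y'\cap\{y\geq a\}}\omega^{m}=(4\pi a)^{-m}I(a)
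\geq(4\pi a)^{-m}\int_{Y'\cdot A_{\xi}}\beta^{m-1}.
\]
The inequality between the outer terms extends to all $a>0$ by
monotonicity. It is an equality when $m=n$, because $\beta^{n}=0$. This
proves \eqref{horoball}.

For the second assertion, choose a point $\xi_{i}$ for each component
$D_{i}$. Let $Y'$ be the closure of the preimage of $Y\setminus D$ under
the covering $\hh^{n}/\Lambda_{\xi_{i}}\to X^{o}$. Near the zero section
$Y'$ is a copy of $Y$ near $D_{i}$. So it is analytic, and
\[
\int_{Y'\cdot A_{\xi_{i}}}\beta^{m-1}=(-D_{i})^{m-1}\cdot D_{i}\cdot Y.
\]
A point $x\in X^{o}$ has exactly $\nu(x,s)$ preimages in the disjoint
union of the sets $\{y\geq1/s\}/\Lambda_{\xi_{i}}$. Summing over $i$ with
$a=1/s$ finishes the proof.
\end{proof}

\begin{corollary}\label{big}
Let $(X,D)$ be a toroidal compactification and let $Y\not\subset D$ be an
irreducible subvariety of dimension $m\geq1$. Suppose that
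$\nu(x,s)\leq e^{m}$ for all $x$. Then
\[
\delta(Y)\leq\left(\frac{4\pi e}{s}\right)^{m}L^{m}\cdot Y,
\]
and $(L-tD)|_{Y}$ is big for $0\leq t<s/(4\pi e)$.
\end{corollary}

\begin{proof}
The inequality is immediate from Lemma \ref{volume}. For bigness we may
increase $t$ slightly and assume that it is rational. Let $k$ be large
and divisible. Since $kL$ is trivial on $D$, there are exact sequences
\[
0\to\oo_{Y}(kL-(j+1)D)\to\oo_{Y}(kL-jD)\to\oo_{Y\cap D}(-jD)\to0.
\]
The divisor $L$ is nef, and $-D$ is ample of degree $\delta(Y)$ on the
scheme $Y\cap D$. By asymptotic Riemann--Roch,
\begin{align*}
h^{0}(Y,k(L-tD))&\geq h^{0}(Y,kL)-\sum_{j=0}^{kt-1}h^{0}(Y\cap D,-jD)\\
&=\frac{k^{m}}{m!}\left(L^{m}\cdot Y-t^{m}\delta(Y)\right)+o(k^{m}).
\end{align*}
The leading coefficient is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Corollary \ref{choices}(1) with Corollary \ref{big}, and note that
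$43\cdot4\pi e<1500$. The last assertion is the case $Y=X$, since
$K_{X}+\alpha D=(n+1)L-(1-\alpha)D$.
\end{proof}

\section{Applications}\label{applications}

This section contains the proofs of Theorems \ref{GGL}, \ref{cusps} and
\ref{euler}.

\subsection{Bounds on the exceptional locus}

Nadel \cite{Nadel} observed that a section of a multiple of $L-tD$ with
$t>\frac12$ can be used to cancel the poles of the hyperbolic metric while
keeping its curvature negative. The same device was applied to volume
forms in \cite{Bru} and \cite{Cad}. The threshold $\frac12$ is beyond the
range where $L-tD$ is always ample, but in large dimension it is within
the range of Corollary \ref{big}. We need the criterion for sections
defined only on a subvariety, so we include its proof.

\begin{lemma}\label{nadel}
Let $(X,D)$ be a toroidal compactification, $W\not\subset D$ an irreducible
subvariety of dimension $l\geq1$, and $t>\frac12$ a rational number.
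Suppose that $k(L-tD)|_{W}$ has a non-zero section for some sufficiently
divisible $k>0$. Then $W$ is of general type and contains no Zariski
dense entire curve. If $W$ is a curve of geometric genus $g$, then
$2g-2\geq(2-1/t)L\cdot W$.
\end{lemma}

\begin{proof}
Regard the section as a section $\psi$ of $kL|_{W}$, with its invariant
norm. Fix $a$ with $1/t<a<2$ and put $\rho=\|\psi\|^{2a/k}$. Then
$dd^{c}\log\rho=-a\omega$ away from $D$ and from the zeros of $\psi$. If
$\epsilon$ is a local equation of $D$, then near $D$
\begin{equation}\label{rho}
\rho=O\left(|\epsilon|^{2at}\bigl|\log|\epsilon|\bigr|^{a}\right)=o(|\epsilon|^{2}).
\end{equation}
In particular $\rho$ is bounded. By \eqref{omega}, near $D$ the form
$\omega$ is bounded by a smooth metric on the logarithmic tangent bundle.
Finally, on a complex submanifold of dimension $j$ in $\hh^{n}$, the Gauss
equation gives
\begin{equation}\label{gauss}
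dd^{c}\log\omega^{j}\geq(j+1)\omega,
\end{equation}
where the logarithm is that of the local density.

Let $\pi:\widetilde W\to W$ be a resolution such that $\pi^{-1}(D)$ has
normal crossings. The form $\Psi=\pi^{*}(\rho\,\omega^{l})$ is bounded, by
\eqref{rho}. On a Zariski open set it is smooth and positive, and there
\[
dd^{c}\log\Psi\geq(l+1-a)\pi^{*}\omega>0.
\]
Its local weights therefore extend as plurisubharmonic functions. They
define a singular metric on $K_{\widetilde W}$ whose curvature current is
positive, and is a K\"ahler form on a non-empty open set. By Theorem 1.2
in \cite{Bou}, such a line bundle is big.

Suppose that $f:\cc\to W$ has Zariski dense image, and let
$\Theta=f^{*}(\rho\,\omega)$. By \eqref{rho}, $\Theta$ extends continuously
by zero across $f^{-1}(D)$. It is smooth and positive off a discrete set,
on which it vanishes. Where it is positive, \eqref{gauss} gives
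\[
dd^{c}\log\Theta\geq(2-a)f^{*}\omega\geq\frac{2-a}{\sup\rho}\,\Theta.
\]
The Ahlfors--Schwarz lemma on discs of increasing radius gives
$\Theta\equiv0$, a contradiction.

If $W$ is a curve, let $b$ be the number of points of its normalization
lying over $D$. The Schwarz lemma and Gauss--Bonnet give
$2L\cdot W\leq2g-2+b$. The section gives $b\leq D\cdot W\leq L\cdot W/t$.
The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GGL}]
Let $m_{0}=2500\log n\log\log n$, which is less than $n$, and let
$t=10/19$. Then $\frac12<t<18/(4\pi e)$. By Corollaries \ref{choices}(2) and
\ref{big}, on every irreducible subvariety $Y\not\subset D$ of dimension at
least $m_{0}$ we may choose a non-zero section $\psi_{Y}$ of a multiple of
$L-tD$.

Start from the closed set $X$ and repeat the following operation. Discard
the components contained in $D$, and replace each remaining component $Y$
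of dimension at least $m_{0}$ by the zero set of $\psi_{Y}$. After finitely
many steps we reach a closed set $Z$ of dimension less than $m_{0}$.

Let $W\not\subset Z\cup D$ be an irreducible subvariety of positive
dimension. At some step $W$ lies in a component $Y$ but not in the zero
set of $\psi_{Y}$. Hence Lemma \ref{nadel} applies to $W$. This proves (2),
and also (3) because $2-1/t=1/10$. For (1), take $W$ to be the Zariski
closure of the entire curve.
\end{proof}

\begin{question}
Can the dimension of $Z$ in Theorem \ref{GGL} be bounded independently of
$n$?
\end{question}

\subsection{Bounds on the number of cusps}

We first give examples which show that Theorem \ref{main} is close to
optimal.

\begin{proposition}\label{sharp}
For every sufficiently large $n$ there is a toroidal compactification
$(X,D)$ of dimension $n$ such that
\[
\delta(X)\geq\frac{6^{n}}{n!}L^{n},
\qquad\text{and}\qquad
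\delta_{\xi}\leq24^{n-1}(n-1)!\ \text{ at every cusp}.
\]
\end{proposition}

\begin{proof}
Equip $R=\zz[i]^{n+1}$ with the form
$|u_{1}|^{2}+\dots+|u_{n}|^{2}-|u_{0}|^{2}$, and let $\Gamma$ be the group of
isometries of $R$ congruent to $1$ modulo $3$. The eigenvalues of an
elliptic or parabolic element of $\Gamma$ are roots of unity by Kronecker's
theorem, hence equal to $1$. So $\Gamma$ embeds in $\PU(1,n)$ and defines a
toroidal compactification. Its parabolic fixed points are the lines
spanned by primitive null vectors $v\in R$, and each line contains four
such vectors. Since $R$ is unimodular, $N_{\xi}=3i\la\cdot,v\ra v$.

The maps $E_{6w}$ of \eqref{eichler}, with $w\in R\cap v^{\perp}$, belong to
$\Gamma$. The commutator of $E_{6w}$ and $E_{6w'}$ is
$T_{\xi}^{24\im\la w,w'\ra}$. The form $\im\la\cdot,\cdot\ra$ is unimodular
on $(R\cap v^{\perp})/\zz[i]v$. Hence $\mathrm{Pf}_{\xi}\leq24^{n-1}$, which
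is the second inequality.

For the first, we count zeros of a quadratic form in $2n+2$ integer
variables. By the circle method, see Theorem 5 in \cite{HB}, the number of
null vectors $v\in R$ with $\|v\|_{x}^{2}\leq T$ is asymptotic to
$\mathfrak{S}JT^{n}$ as $T\to\infty$. Here $\mathfrak{S}$ is the singular
series and $J$ the singular integral. The group $\mathrm{U}(1,n)$ preserves
the form and Lebesgue measure, so $J$ does not depend on $x$. At the center
of the ball we find
\[
J=\pi\int_{0}^{1/2}\frac{\pi^{n}r^{n-1}}{(n-1)!}\,dr=\frac{\pi^{n+1}}{2^{n}n!}.
\]
Primitive quadratic Gauss sums modulo $c$ have absolute value at most
$\sqrt{2c}$ and vanish for $c=2$. Thus
$|\mathfrak{S}-1|\leq\sum_{c\geq3}c(2/c)^{n+1}$, which tends to zero with
$n$. By M\"obius inversion, restricting to primitive vectors divides the
count by $\zeta_{\qq(i)}(n)$, which tends to one. Therefore, for large $n$
and every $x$,
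\[
\lim_{s\to\infty}\frac{\nu(x,s)}{s^{n}}
=\frac{\mathfrak{S}J}{4\cdot3^{n}\zeta_{\qq(i)}(n)}\geq\frac{(\pi/6)^{n}}{2\,n!}.
\]
Fatou's lemma and the equality in Lemma \ref{volume} give
$\delta(X)\geq(2\pi^{2}/3)^{n}L^{n}/(2\,n!)$. As $2\pi^{2}/3>6$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cusps}]
Let $s=n/(43\log^{2}n)$. By \eqref{pfaffian}, Corollaries \ref{choices}(1)
and \ref{big}, and \eqref{gaussbonnet},
\[
q\,(n-1)!\leq\delta(X)\leq\left(\frac{4\pi e}{s}\right)^{n}L^{n}
=n!\left(\frac es\right)^{n}\Vol(X^{o}).
\]
Since $43e<117$, this is the upper bound. The examples of Proposition
\ref{sharp} satisfy
\[
q\geq\frac{6^{n}L^{n}}{n!\,24^{n-1}(n-1)!}\geq\frac{\Vol(X^{o})}{(16\pi)^{n}n!}.
\]
The last assertion follows from Stirling's formula.
\end{proof}

\subsection{Bounds on the Euler characteristic}

For a lattice with torsion we also have to bound the rotational part of a
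cusp group. We use the sharp form of Jordan's theorem \cite{Collins},
which depends on the classification of finite simple groups.

\begin{theorem}[Collins]\label{jordan}
For $d\geq71$, every finite subgroup of $\mathrm{GL}_{d}(\cc)$ has an abelian
normal subgroup of index at most $(d+1)!$.
\end{theorem}

\begin{lemma}\label{rotation}
If $n\geq72$, then $[\Gamma_{\xi}:\Lambda_{\xi}]\leq6^{n-1}n!$ for every
parabolic fixed point $\xi$ of a lattice $\Gamma\leq\PU(1,n)$.
\end{lemma}

\begin{proof}
By Theorem \ref{jordan}, the group
$\Gamma_{\xi}/\Lambda_{\xi}\leq\mathrm{U}(n-1)$ has an abelian subgroup $H$ of
index at most $n!$. It acts faithfully on $H_{1}(A_{\xi},\qq)$, which has
dimension $2n-2$. On an irreducible rational summand $H$ acts through a
cyclic group, of order $c$ say, and the summand has dimension $\phi(c)$,
where $\phi$ is Euler's function. Since $c\leq6^{\phi(c)/2}$ for all $c$, we
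get $\#H\leq6^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euler}]
Let $\xi_{1},\dots,\xi_{q}$ represent the cusps, and let
$s=n/(43\log^{2}n)$. Unfolding the integral of $\nu$, and using
\eqref{horoball}, \eqref{pfaffian} and Lemma \ref{rotation}, we obtain
\[
\int_{\hh^{n}/\Gamma}\nu(x,s)\,\omega^{n}
=\left(\frac{s}{4\pi}\right)^{n}\sum_{i=1}^{q}
\frac{\delta_{\xi_{i}}}{[\Gamma_{\xi_{i}}:\Lambda_{\xi_{i}}]}
\geq\left(\frac{s}{4\pi}\right)^{n}\frac{q}{6^{n-1}n}.
\]
By Corollary \ref{choices}(1) and \eqref{gaussbonnet}, the left side is at
most $e^{n}|\chi(\Gamma)|/(n+1)$. The theorem follows, since
$6\cdot43\cdot4\pi e<9000$.
\end{proof}

\begin{corollary}\label{wang}
Fix $B>0$. Up to conjugation, there are only finitely many pairs
$(n,\Gamma)$ with $n\geq2$, $\Gamma\leq\PU(1,n)$ a non-uniform lattice, and
$|\chi(\Gamma)|\leq B$.
\end{corollary}

\begin{proof}
Theorem \ref{euler} bounds $n$. For each fixed $n\geq2$, Wang's theorem
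\cite{Wang} says that there are finitely many conjugacy classes of
lattices of bounded covolume.
\end{proof}

\end{document}
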